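# Termination of flips in codimension two, with applications in dimensions four, five and six

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension, a sequence of klt flips is eventually an isomorphism in codimension two. The coefficients may be real and the varieties need not be proper. We deduce termination of flips for all log canonical fourfolds with real boundary over any base, and for all log canonical fivefolds over a base of dimension at least two. We also deduce that every sequence of flips starting from a smooth projective variety of dimension at most six terminates. The fourfold theorem holds for NQC generalized pairs. We show that it fails for arbitrary nef parts, already in dimension three.

## 1. Introduction

We work over $\mathbb C$. Pairs $(X,B,\mathbf M)$ are generalized pairs with real coefficients; ordinary pairs are the case $\mathbf M=0$. Definitions are in §2.

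### Previous results

Fujino [F1, F2] proved termination of flips for projective canonical fourfold pairs with rational boundary, extending [KMM]. Termination was later proved for:

- klt fourfolds with $-(K_X+B)$ numerically equivalent to an effective divisor (Alexeev–Hacon–Kawamata [AHK]);
- pseudo-effective lc fourfolds (Chen–Tsakanikas [CT], Moraga [Mo]);
- klt pairs of general type in dimension at most five (Han–Liu–Zhuang [HLZ]);
- klt pairs with big boundary (Hashizume [Ha]).

The strongest results I know without a positivity hypothesis are in two 2026 preprints of OpenAI. They prove termination for projective lc fourfolds with rational boundary [O1], and for generalized lc pairs with rational data on $\mathbb Q$-factorial compact Kähler fourfolds [O2]. Both assume dimension four, rational coefficients and compactness.

### New results

For a sequence of flips $X_0\dashrightarrow X_1\dashrightarrow\cdots$, let $a_i(v)$ be the log discrepancy of a divisor $v$ with respect to the $i$-th pair.

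**Theorem A.** *Consider an infinite sequence of flips of klt pairs, of any dimension.*

1. *For every real $\theta\le2$, the sets $\{v: a_i(v)<\theta\}$ and $\{v:a_i(v)\le\theta\}$ are independent of $i$ for $i\gg0$.*
2. *If $\mathbf M$ is NQC, for example zero, then the flipping and flipped loci have codimension at least three for $i\gg0$.*

**Theorem B.** *Every sequence of flips of NQC lc pairs of dimension at most four, over any base $T$, is finite. In particular this holds for ordinary lc pairs with real boundary.*

**Theorem C.** *Let $(X,B)$ be an ordinary lc fivefold with real boundary, and let $X\to T$ be projective and surjective. A sequence of flips of $(X,B)$ over $T$ is finite in each of the following cases.*

1. *$\dim T\ge2$.*
2. *All flipping loci lie over one proper closed subset of $T$.*
3. *$K_X+B$ is $\mathbb R$-linearly equivalent over $T$ to an effective divisor.*
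4. *$\dim T=1$, provided minimal log discrepancies of lc fivefold pairs are lower semicontinuous.*

The proviso in (4) is a case of Theorem 1.1 of Landi's recent preprint [La]. Nothing else in this paper depends on a 2026 preprint. Case (3) is the expected consequence of Theorem B by Birkar's method [Bi].

The other cases need no positivity. For example, **flips terminate for every projective klt fivefold whose Albanese image has dimension at least two**. Indeed, all varieties in the flipping diagrams have rational singularities, so they map compatibly to the Albanese variety. Given [La], positive irregularity suffices.

**Theorem D.** *Let $X$ be a normal projective $\mathbb Q$-Gorenstein variety all of whose exceptional divisors have discrepancy at least one. For example, $X$ may be smooth, or Gorenstein and terminal. Every sequence of $K_X$-flips starting from $X$ is eventually an isomorphism in codimension three. It is finite if $\dim X\le6$.*

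**Theorem E.** *There is a projective $\mathbb Q$-factorial klt threefold pair $(X,0,\mathbf M)$, with $\mathbf M$ nef, that has an infinite sequence of flips. So NQC cannot be dropped from Theorem A(2) or Theorem B.*

I do not prove termination for arbitrary projective fivefolds over a point.

### Method and credit

The proof of Theorem A uses a difficulty function in the tradition of Shokurov, [F2] and [AHK]. The idea of bounding a difficulty below using Hodge theory and divisors produced from local class groups appears, for fourfolds, in [O1]. Lemma 3.1 is a version of that local argument.

Three ingredients remove the restrictions on coefficients, dimension and properness:

- we count divisors below one threshold at a time;
- we regularize this infinite count by an additive Euler characteristic;
- we show that the weight-four part of $IH^3$ is invariant under small modifications of terminal varieties.

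## 2. Conventions

Varieties are quasi-projective. A *pair* $(X,B,\mathbf M)$ consists of a normal variety $X$, an effective $\mathbb R$-divisor $B$, and a b-divisor $\mathbf M$. We require that $\mathbf M$ descends to an $\mathbb R$-Cartier divisor, nef over $X$, on a projective birational model of $X$. We also require that the *adjoint* $K_X+B+\mathbf M_X$ is $\mathbb R$-Cartier. For log discrepancies and the terms klt, dlt and lc, see [KM, BZ, HL]. A divisor over $X$ is identified with its normalized valuation.

A *flip* is a diagram
$$X\xrightarrow{\ \phi\ }Z\xleftarrow{\ \phi^+}X^+$$
of small projective birational morphisms of normal varieties, where $\phi$ is not an isomorphism. The adjoint of $(X,B,\mathbf M)$ is anti-ample over $Z$, and that of $(X^+,B^+,\mathbf M)$ is ample over $Z$. Here $B^+$ is the strict transform of $B$. There is no condition on Picard numbers or $\mathbb Q$-factoriality.

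In a sequence of flips $X_i\to Z_i\leftarrow X_{i+1}$, we call $\mathbf M$ *NQC* if it is a finite sum $\sum\mu_l\mathbf M_l$ with $\mu_l>0$, where each $\mathbf M_l$ is b-Cartier and nef over every $X_i$. The sequence is *over $T$* if all $X_i$ and $Z_i$ are compatibly projective over a normal variety $T$. In that case all nefness conditions are imposed over $T$. Theorem A needs no common base.

**Lemma 2.1.** *In a flip of dimension $n$, the morphisms $\phi$ and $\phi^+$ fail to be isomorphisms over the same closed set $\Sigma\subset Z$. Let $P=\phi^{-1}(\Sigma)$ and $P^+=(\phi^+)^{-1}(\Sigma)$ be the flipping and flipped loci.*

1. *Log discrepancies do not decrease. That of $v$ increases exactly when its centre on $Z$ lies in $\Sigma$.*
2. *$\dim P+\dim P^+\ge n-1+\dim\Sigma$.*
3. *Let $Y\subset X$ be a subvariety that meets $P$ and is not contained in it, with strict transform $Y^+$. Then $Y^+$ meets $P^+$, and $\dim(Y\cap P)+\dim(Y^+\cap P^+)\ge\dim Y-1$.*

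*Proof.* Where one morphism is an isomorphism, both adjoints are pulled back from $Z$. Ampleness then forces the other morphism to be an isomorphism there.

Let $\Gamma$ be the normalized graph. Let $F$ be the pullback to $\Gamma$ of the first adjoint minus that of the second. Then $F$ is exceptional and anti-ample over $Z$. By the negativity lemma [KM, 3.39], $F\ge0$ and its support is the full preimage of $\Sigma$. The log discrepancy of $v$ changes by $v(F)$, which proves (1).

The divisor $\operatorname{Supp}F$ maps finitely to $P\times_\Sigma P^+$ and surjects onto $\Sigma$. This gives (2). For (3), intersect $\operatorname{Supp}F$ with the strict transform of $Y$ in $\Gamma$. The intersection is nonempty and has dimension $\dim Y-1$. ∎

We write $\Sigma_i$, $P_i\subset X_i$ and $P_i^+\subset X_{i+1}$ for the loci of the $i$-th flip.

## 3. Topology of terminal varieties

Fix $n\ge3$. Cohomology has rational coefficients unless stated otherwise, and $\operatorname{Gr}_m$ denotes the graded piece of weight $m$. For an algebraic set $Q$, put
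$$e(Q)=\sum_r(-1)^r\dim\operatorname{Gr}_{2n-4}H^r_c(Q).$$
This is additive for a decomposition into a closed subset and its complement. Since $H^r_c$ has weights at most $r$, only $r\ge2n-4$ contributes. Hence:

$$\text{if }\dim Q\le n-2,\text{ then }e(Q)\text{ is the number of }(n-2)\text{-dimensional components of }Q. \tag{3.1}$$

Let $Y$ be a $\mathbb Q$-factorial terminal $n$-fold, and let $j:Y^{\rm sm}\to Y$ be the inclusion of its smooth locus. Write $a_Y$ for log discrepancies with respect to $(Y,0)$. The singular locus has codimension at least three. Choose a Whitney stratification with open stratum $Y^{\rm sm}$. For each connected stratum $S$ of codimension three, put
$$\sigma(S)=\dim H^0(S,R^3j_*\mathbb Q).$$

**Lemma 3.1.** *There are at least $\sigma(S)$ divisors $v$ with centre $\overline S$ such that $a_Y(v)=2$ and $v(D)\ge1$ for every prime divisor $D\supset S$.*

*Proof.* Let $\eta$ be the generic point of $S$. Let $R=\mathcal O_{Y,\eta}$, with residue field $\kappa$, henselization $R^h$ and strict henselization $R^{sh}$.

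*Step 1: $\operatorname{rank}\operatorname{Cl}(R^h)\ge\sigma(S)$.* Lift a transcendence basis of $\kappa$ to $R$. This exhibits $R^{sh}$ as the henselization of a terminal threefold at a closed point, over a field $\bar\kappa$ abstractly isomorphic to $\mathbb C$.

For an isolated rational complex singularity, the first Chern class identifies the analytic local class group with $H^2(\text{link},\mathbb Z)$ [Fl, 6.1]. The henselian and analytic class groups agree, since both agree with that of the completion [El]. By comparison with étale cohomology, $\operatorname{Cl}(R^{sh})$ is finitely generated and the Kummer map
$$\operatorname{Cl}(R^{sh})\otimes\mathbb Q_\ell\longrightarrow (R^2j_*\mathbb Q_\ell(1))_{\bar\eta}$$
is an isomorphism. It is $\operatorname{Gal}(\bar\kappa/\kappa)$-equivariant by functoriality. The Tate twist is trivial because $\mathbb C\subset\kappa$.

Every divisor class is defined over a finite extension, so $R^2j_*\mathbb Q|_S$ has finite monodromy. Poincaré duality on the five-dimensional link makes $R^3j_*\mathbb Q|_S$ its dual. Thus $\sigma(S)$ is the dimension of the Galois invariants in $\operatorname{Cl}(R^{sh})\otimes\mathbb Q$. These are spanned by orbit sums of divisors, which descend to $R^h$.

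*Step 2: a small model.* By Step 1 there is an étale neighbourhood $(Y',\eta')\to(Y,\eta)$, with the same residue field, carrying $\sigma(S)$ Weil divisors that are independent in $\operatorname{Cl}(\mathcal O_{Y',\eta'})\otimes\mathbb Q$. Let $h:Y''\to Y'$ be a small $\mathbb Q$-factorialization [BCHM, 1.4.3]. It is crepant, and $Y''$ is terminal. The fibre over $\eta'$ has dimension at most one. Let $C_1,\dots,C_m$ be its irreducible curves over $\kappa$.

Suppose the strict transform of a $\mathbb Q$-divisor $D'$ on $Y'$ has degree zero on every $C_k$. After shrinking $Y'$ around $\eta'$, it is $h$-numerically trivial. The relative base point free theorem then shows that $D'$ is $\mathbb Q$-Cartier at $\eta'$. Therefore $m\ge\sigma(S)$.

*Step 3: the divisors.* The closure of $C_k$ has codimension two in $Y''$, so $Y''$ is smooth at its generic point. Blowing it up gives a divisor $v_k$ of log discrepancy $2$. If $D\supset S$, the pullback of $D$ to $Y''$ is an effective integral divisor containing $C_k$. Hence $v_k(D)\ge1$.

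The ring $R$ is adically dense in $\mathcal O_{Y',\eta'}$, and $v_k$ is positive on the maximal ideal. So the $v_k$ restrict to distinct normalized valuations of $\mathbb C(Y)$. These are divisorial, and they have the same log discrepancies because $Y'\to Y$ is étale. ∎

Let $IC_Y$ be the intersection complex, normalized to be $\mathbb Q$ in degree zero on $Y^{\rm sm}$. We use its Hodge module structure [Sa], which in this normalization is pure of weight zero.

By the cosupport condition [BBD], the local cohomology of $IC_Y$ along a closed algebraic set of codimension at least $c\geq1$ vanishes in degrees at most $c$. Along a codimension-two stratum inside $Y^{\rm sm}$ it vanishes in degrees at most three. Since $Y$ is smooth in codimension two,

$$\mathcal H^r_N(IC_Y)=0\quad\text{for }r\le3\text{ and every closed }N\subset Y\text{ of codimension}\ge2. \tag{3.2}$$

**Lemma 3.2.** *Let $Y$ and $Y'$ be terminal $n$-folds, projective over a variety $Z$ and isomorphic in codimension one over $Z$. Then*
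$$\dim\operatorname{Gr}_4IH^3(Y)=\dim\operatorname{Gr}_4IH^3(Y').$$

*Proof.* Let $U$ be a common smooth open subset whose complements have codimension at least two. Let $g:Y\to Z$ and $u:U\to Z$ be the structure maps. By (3.2), $IH^3(Y)$ is a mixed Hodge substructure of $H^3(U)$, and
$$\tau_{\le2}Rg_*IC_Y\simeq\tau_{\le2}Ru_*\mathbb Q .$$
Taking third hypercohomology gives
$$\ker\big(IH^3(Y)\to H^0(Z,R^3g_*IC_Y)\big)=\ker\big(H^3(U)\to H^0(Z,R^3u_*\mathbb Q)\big).$$
Call this space $J$. The right side shows that it is the same subspace of $H^3(U)$ for $Y$ and for $Y'$.

By proper base change, the left side is the intersection of the kernels of
$$IH^3(Y)\to H^3(g^{-1}(z),IC_Y),\qquad z\in Z.$$
These are morphisms of mixed Hodge structures. Their targets have weights at most three, because restriction and proper direct image preserve upper bounds on weights. So $J$ is a mixed Hodge substructure and $\operatorname{Gr}_4IH^3(Y)=\operatorname{Gr}_4J$. The same holds for $Y'$. ∎

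**Lemma 3.3.** *Let $Q$ be either $Y$ or a reduced divisor on $Y$. Then*
$$e(Q)\ge-b_2(Y^{\rm sm}\setminus Q)-\dim\operatorname{Gr}_4IH^3(Y)-\sum_{S\subset Q}\sigma(S).$$

*Proof.* Put $Q'=Q\cap Y^{\rm sm}$. By (3.1) and Poincaré duality on $Y^{\rm sm}$,
$$e(Q)=e(Q')=\sum_{r=0}^4(-1)^r\dim\operatorname{Gr}_4H^r_{Q'}(Y^{\rm sm}).$$
The term $r=1$ vanishes: the group is zero if $Q$ is a divisor, and has weights at most two if $Q=Y$. The long exact sequence for cohomology with supports therefore gives
$$e(Q)\ge-b_2(Y^{\rm sm}\setminus Q)-\dim\operatorname{Gr}_4K,$$
where $K=\ker\big(H^3(Y^{\rm sm})\to H^3(Y^{\rm sm}\setminus Q)\big)$.

Removing the strata of codimension at least four does not change $IH^3$, by the cosupport condition. On what remains, $IC_Y=\tau_{\le2}Rj_*\mathbb Q$. We obtain an exact sequence
$$0\to IH^3(Y)\to H^3(Y^{\rm sm})\to\bigoplus_SH^0(S,R^3j_*\mathbb Q).$$
If $S\not\subset Q$, a class in $K$ gives a section of a local system on $S$ that vanishes on $S\setminus Q$. That section is zero. Hence $K/(K\cap IH^3(Y))$ has dimension at most $\sum_{S\subset Q}\sigma(S)$, and the lemma follows. ∎

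**Lemma 3.4.** *Let $D$ be reduced, of pure dimension $n-1$, and regular in codimension one. Let $\widetilde D\to D$ be a projective resolution. Then $e(D)\ge-b_1(\widetilde D)$.*

*Proof.* The number $b_1$ is invariant under proper birational maps of smooth varieties. So we may assume the resolution is an isomorphism over $D^{\rm sm}$. By (3.1) and duality, $e(D)=e(D^{\rm sm})\ge-b_1(D^{\rm sm})$.

The prime divisors of $\widetilde D$ outside $D^{\rm sm}$ are exceptional over the normalization of $D$. By the negativity lemma, their classes in $H^2(\widetilde D)$ are independent. The Gysin sequence then gives $H^1(D^{\rm sm})=H^1(\widetilde D)$. ∎

## 4. Proof of Theorem A

We freely discard finitely many initial flips.

### Terminal models

The exceptional divisors over $X_i$ with $a_i\le1$ form a finite set [KM, 2.36]. These sets decrease with $i$, so we may assume they all equal one set $\mathcal E$.

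Let $Y_i\to X_i$ be a projective $\mathbb Q$-factorial model extracting exactly $\mathcal E$ ([BCHM, 1.4.3]; see [BZ, §4] when $\mathbf M\ne0$). The $Y_i$ are isomorphic in codimension one, and both $Y_i$ and $Y_{i+1}$ are projective over $Z_i$.

The crepant boundary on $Y_i$ is $\Delta_i=\sum_kd_{k,i}D_k$. Here the $D_k$ form a fixed finite list of prime divisors, and $d_{k,i}=1-a_i(D_k)\in[0,1)$ is nonincreasing in $i$. For $v$ exceptional over $Y_i$ we have
$$1<a_i(v)\le a_{Y_i}(v)-v(\Delta_i). \tag{4.1}$$
The second inequality is the negativity lemma applied to $\mathbf M$. In particular, $Y_i$ is terminal.

### Counting below a threshold

Fix $I=(0,\theta)$ or $I=(0,\theta]$ with $\theta\le2$. Let $L_i$ be the set of divisors exceptional over $Y_i$ with $a_i(v)\in I$. Call its members *low*. Then $L_{i+1}\subset L_i$. Among the prime divisors on $Y_i$, only the finitely many $D_k$ can change log discrepancy. So for part (1) it suffices to show that $L_i$ stabilizes.

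For $d\in[0,1)$, put
$$w(d)=\#\{m\in\mathbb Z_{\ge1}:1+m(1-d)\in I\}.$$
This is nondecreasing in $d$. Also $w(0)\le1$, and $w(d)\ge2$ implies $d\ge\frac12$. We may assume that $w_k:=w(d_{k,i})$ is independent of $i$.

For a point or subvariety $V$ of $Y_i$, let $w(V)$ be the maximum of $w(0)$ and the $w_k$ with $V\subset D_k$. For $l\ge1$, let
$$Q_i^l=\{y\in Y_i:w(y)\ge l\}.$$
This is either $Y_i$, which can occur only for $l=1$, or the union of a fixed collection of the $D_k$.

For a subvariety $V\subset Y_i$ of codimension two, let $\nu_i(V)$ be the number of low divisors with centre $V$. Let $s_i$ be the number of low divisors whose centre has codimension at least three.

Call an open set $U\subset Y_i$ *good* if:

- its complement has codimension at least two;
- $U$ and $U\cap\bigcup D_k$ are smooth;
- $\mathbf M$ descends over $U$.

Good open sets exist.

**Lemma 4.1.** *Let $U\subset Y_i$ be good.*

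1. *Only finitely many low divisors have centre in $Y_i\setminus U$.*
2. *If the centre of a low divisor meets $U$, it has codimension two. Moreover $\nu_i(V)=w(V)$ for every $V$ of codimension two meeting $U$.*
3. *$\nu_i(V)\ge w(V)$ for every $V$ of codimension two.*
4. *For $l\ge2$, the divisor $Q_i^l$ is regular in codimension one.*

*Proof.* We use the standard fact that log discrepancies for a reduced simple normal crossing pair are nonnegative integers, and vanish exactly for the monomial valuations along its strata.

(1) Take a log resolution $W\to Y_i$ on which $\mathbf M$ descends and the preimage of $Y_i\setminus U$ is a divisor. Let $G=\sum G_\alpha$ consist of the exceptional divisors and the strict transforms of the $D_k$. Then
$$a_i(v)=a(v;W,G)+\sum_\alpha a_i(G_\alpha)\,v(G_\alpha).$$
If $v$ is centred outside $U$, then $v(G_\alpha)\ge1$ for some exceptional $G_\alpha$, and $a_i(G_\alpha)>1$. So $a_i(v)\le2$ forces $a(v;W,G)=0$. Thus $v$ is monomial. Its weights are bounded because all $a_i(G_\alpha)$ are positive.

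(2) Let the centre of $v$ meet $U$ and have codimension $c\ge2$. Choose regular parameters $x_1,\dots,x_c$ at its generic point so that locally $\Delta_i=d\cdot\{x_1=0\}$, possibly with $d=0$. Then
$$a_i(v)=(1-d)v(x_1)+v(x_2)+\dots+v(x_c)+q.$$
Here $q\in\mathbb Z_{\ge0}$, and $q=0$ exactly when $v$ is monomial. The bound $a_i(v)\le2$ forces $c=2$, $v(x_2)=1$ and $q=0$. So the low divisors with this centre are the monomial valuations with weights $(m,1)$, for $1\le m\le w(d)$.

(3) and (4). The variety $Y_i$ is smooth at the generic point of $V$. Applying (4.1) to the blow-up of $V$ gives $\operatorname{mult}_V\Delta_i<1$. Hence at most one $D_k$ with $d_{k,i}\ge\frac12$ contains $V$, and it is generically smooth along $V$. This proves (4).

If $w(V)=1$, the blow-up of $V$ is low by (4.1). If $w(V)=w_k\ge2$ with $V\subset D_k$, choose parameters with $D_k=\{x_1=0\}$. The monomial valuations with weights $(m,1)$, for $m\le w_k$, are then low by (4.1). ∎

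By Lemma 4.1, the following is a well-defined integer:
$$\delta_i=\sum_{l\ge1}e(Q_i^l)+\sum_{\operatorname{codim}V=2}\big(\nu_i(V)-w(V)\big)+s_i .$$

**Lemma 4.2.** *$\delta_i-\delta_{i+1}=\#(L_i\setminus L_{i+1})$.*

*Proof.* Choose a common open subset $U$ that is good in both $Y_i$ and $Y_{i+1}$. By (3.1),
$$\sum_le(Q_i^l\setminus U)=\sum_{V\subset Y_i\setminus U}w(V),$$
where $V$ runs over subvarieties of codimension two in $Y_i$. Additivity of $e$ and Lemma 4.1(2) give
$$\delta_i=\sum_le(Q_i^l\cap U)+\#\{v\in L_i:\text{the centre of }v\text{ misses }U\}.$$
The same formula holds for $i+1$, with the same first term.

Both models are proper over $Z_i$, so the same divisors have a centre on each. Whether that centre meets $U$ does not depend on the model. Finally, by Lemma 4.1(2), $L_i$ and $L_{i+1}$ have the same members with centre meeting $U$. ∎

**Lemma 4.3.** *The integers $\delta_i$ are bounded below.*

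*Proof.* The middle sum in $\delta_i$ is nonnegative by Lemma 4.1(3).

For $l\ge2$, Lemmas 4.1(4) and 3.4 give $e(Q_i^l)\ge-\sum_kb_1(\widetilde D_k)$. This bound is independent of $i$, because consecutive models of $D_k$ are birational and proper over $Z_i$. Only $l\le\max(1,\max_k w_k)$ contribute.

For $l=1$, apply Lemma 3.3. The number $b_2(Y_i^{\rm sm}\setminus Q_i^1)$ is independent of $i$, since removing a set of codimension at least two from a smooth variety does not change $H^2$. The number $\dim\operatorname{Gr}_4IH^3(Y_i)$ is independent of $i$ by Lemma 3.2.

It remains to show that $\sum_{S\subset Q_i^1}\sigma(S)\le s_i$. For this it suffices that the divisors $v$ given by Lemma 3.1 for $S\subset Q_i^1$ are low.

- If $w(0)=1$, then $I=(0,2]$, and $a_i(v)\le2$ by (4.1).
- Otherwise $S\subset D_k$ for some $k$ with $w_k\ge1$. Then (4.1) gives $a_i(v)\le2-d_{k,i}$, and $2-d_{k,i}\in I$.

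In both cases $v$ is low. ∎

Lemmas 4.2 and 4.3 show that $L_i$ stabilizes. This proves Theorem A(1).

### Proof of Theorem A(2)

Let $V$ be a codimension-two component of $P_i$ or of $P_i^+$. There are two cases. We show that each occurs for only finitely many $i$.

*Case 1: $V$ is the centre of a member of $\mathcal E$.* We argue as in [AHK, Lemma 2.14]. The minimal log discrepancy at the generic point of $V$ is computed by a member of $\mathcal E$. Suppose this case occurs infinitely often. Then one divisor $E\in\mathcal E$ computes it infinitely often, on the same side of the flip. By Lemma 2.1(1), the resulting minimal log discrepancies strictly increase.

Cutting by general hyperplanes turns them into minimal log discrepancies of klt surface germs. When $\mathbf M=0$, the coefficients lie in a fixed finite set. This contradicts the ascending chain condition for surfaces [Al].

The NQC case reduces to this one. On a log resolution of the surface germ to which the $\mathbf M_l$ descend, each $\mathbf M_l$ is globally generated, since the singularity is rational [Li, 12.1]. Fix an integer $N>\max\mu_l$. Replace $\mu_l\mathbf M_l$ by $\mu_l/N$ times a sum of $N$ general members of its linear system. This gives an ordinary pair with the same minimal log discrepancy and with coefficients in a fixed finite set.

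*Case 2: $V$ is not such a centre.* The terminal model is then an isomorphism over the generic point of $V$, so that point is smooth. The blow-up $v$ of $V$ has log discrepancy in the finite set
$$\Theta=(1,2]\cap\Big\{2-\sum m_kb_k-\sum n_l\mu_l:\ m_k,n_l\in\mathbb Z_{\ge0}\Big\},$$
where the $b_k$ are the coefficients of $B_0$. The $n_l$ are integers because the $\mathbf M_l$ are b-Cartier, and are nonnegative by the negativity lemma.

If $V\subset P_i$, then $a_i(v)=\theta<a_{i+1}(v)$ for some $\theta\in\Theta$. If $V\subset P_i^+$, then $a_i(v)<\theta=a_{i+1}(v)$ for some $\theta\in\Theta$. By part (1), either happens for only finitely many $i$. ∎

**Corollary 4.4.** *Every sequence of flips of NQC klt pairs of dimension $n\le4$ is finite.*

*Proof.* Otherwise Theorem A(2) and Lemma 2.1(2) give $2(n-3)\ge n-1$, that is, $n\ge5$. ∎

## 5. Log canonical pairs and Theorem B

One can run the minimal model program (MMP) for a $\mathbb Q$-factorial NQC dlt pair over a base [BCHM, BZ, HL]. Assume that flips terminate for NQC klt pairs of dimension less than $n$. Then the following are known for such an MMP in dimension $n$.

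**(S)** After finitely many steps, all steps are flips whose flipping loci are disjoint from the reduced part of the boundary [LMT].

**(T)** The MMP terminates if the adjoint is $\mathbb R$-linearly equivalent over the base to an effective divisor ([Bi], [HMX]; [CT, Theorem 4.1] for generalized pairs). In particular, it terminates if the variety is birational to the base.

By Corollary 4.4, (S) and (T) hold for $n\le5$. We need the following form of (S), which uses the usual lifting argument as in [Bi].

**Lemma 5.1.** *Consider an infinite sequence of flips over $T$ of NQC pairs $(X_i,B_i,\mathbf M)$ of dimension at most five. Assume only that each pair is lc near $P_i$. Then $P_i$ is disjoint from the non-klt locus for $i\gg0$.*

*Proof.* We construct projective birational morphisms $Y_i\to X_i$ from $\mathbb Q$-factorial dlt pairs $(Y_i,\Delta_i,\mathbf M)$ with two properties. The adjoint of $Y_i$ is nef over $X_i$, and the morphism is crepant over the lc locus of $X_i$.

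Start with a log resolution of $X_0$. As boundary take the reduced exceptional divisor plus the strict transform of $B_0$, with coefficients truncated at one. Run an MMP over $X_0$. It terminates by (T). The negativity lemma shows that its output $Y_0$ is crepant over the lc locus.

Given $Y_i$, run an MMP over $Z_i$. By (T) it ends with a model $Y_{i+1}$. The variety $Z_i$ is covered by two open sets.

- Over $Z_i\setminus\Sigma_i$ the adjoint is already nef, so nothing changes.
- Over the complement of the image of the non-lc locus, $X_{i+1}$ is the relative log canonical model of $Y_i$. So there $Y_{i+1}\dashrightarrow X_{i+1}$ is a crepant morphism.

Thus $Y_{i+1}\to X_{i+1}$ has the required properties.

Together these programs form an MMP over $T$. By (S), the map $Y_i\dashrightarrow Y_{i+1}$ is an isomorphism near $\lfloor\Delta_i\rfloor$ for $i\gg0$. For such $i$, suppose a closed point $x\in P_i$ is non-klt. Then some closed point $y\in\lfloor\Delta_i\rfloor$ lies over $x$. A divisor $v$ with centre $y$ satisfies $a_i(v)=a_{i+1}(v)$. This contradicts Lemma 2.1(1). ∎

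**Corollary 5.2.** *In an infinite sequence of flips over $T$ of NQC lc pairs of dimension at most five, $P_i$ and $P_i^+$ have codimension at least three for $i\gg0$.*

*Proof.* By Lemma 5.1, we may assume that every $P_i$ misses the non-klt locus. By Lemma 2.1(1), so does every $P_i^+$, and the flips identify the non-klt loci. Remove these loci from the $X_i$, and their images from the $Z_i$. Theorem A(2) applies to what remains, since it requires no properness. ∎

**Proof of Theorem B.** An infinite sequence would give $2(n-3)\ge n-1$, by Corollary 5.2 and Lemma 2.1(2). This is impossible for $n\le4$. ∎

## 6. Fivefolds: proof of Theorem C

Suppose the sequence is infinite.

### Cases (2) and (3)

We follow Birkar's threshold argument [Bi]. In both cases there is an effective $\mathbb R$-Cartier divisor
$$D\sim_{\mathbb R,T}\lambda(K_X+B),\qquad\lambda\in\{0,1\},$$
whose strict transforms $D_i$ satisfy $P_i\subset\operatorname{Supp}D_i$. In case (2), pull back an effective Cartier divisor on $T$ containing the given closed set. In case (3), use the given effective divisor, which is negative on all flipping curves. For every $c\ge0$, our sequence is also a sequence of flips of the pairs $(X_i,B_i+cD_i)$.

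Suppose that for $i\gg0$ we have closed sets $N_i\subset X_i$ that miss $P_i$ and are identified by the flips. Initially take $N_i=\varnothing$. Let $c_i$ be the log canonical threshold of $D_i$ with respect to $(X_i,B_i)$ on $X_i\setminus N_i$. It is finite because $P_i\subset\operatorname{Supp}D_i\setminus N_i$. It is nondecreasing in $i$ by Lemma 2.1(1).

Log canonical thresholds in a fixed dimension, with coefficients in fixed finite sets, satisfy the ascending chain condition [HMX, Theorem 1.1]. So $c_i$ equals a constant $c$ for $i\gg0$. By Lemma 5.1, $P_i$ eventually misses the non-klt locus of $(X_i,B_i+cD_i)$.

Add this locus to $N_i$ and repeat. The new thresholds are greater than $c$, because $(X_i,B_i+cD_i)$ is klt outside the enlarged set. Iterating gives an infinite strictly increasing sequence of thresholds, contradicting [HMX]. ∎

### A bound on contracted subvarieties

The use of hard Lefschetz in the next lemma goes back to Wiśniewski [Wi].

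**Lemma 6.1.** *Let $Y\to T$ be a projective surjective morphism of varieties, and put $d=\dim Y-\dim T$. Assume that $T$ is smooth and that some projective resolution $W\to Y$ is smooth over $T$. Let $L$ be a line bundle on $Y$ that is ample on a general fibre. If $L$ is trivial on a subvariety $V$ of some fibre $Y_t$, then $2\dim V\le d$.*

*Proof.* Let $k=\dim V$, and let $H$ be relatively ample on $Y$. Choose a $k$-dimensional subvariety of $W_t$ mapping onto $V$. Its class $\xi\in H^{2d-2k}(W_t)$ satisfies
$$L\cdot\xi=0,\qquad H^k\cdot\xi\ne0 .$$
By Ehresmann's theorem we can transport $\xi$ to a general fibre $W_s$, preserving both relations. There $W_s\to Y_s$ is a resolution and $L$ is ample on $Y_s$.

The decomposition theorem [BBD] gives
$$H^*(W_s)=IH^*(Y_s)\oplus C^*$$
as $H^*(Y_s)$-modules. We have $C^{2d}=0$, since $W_s$ and $Y_s$ have the same number of irreducible components.

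Suppose $2k>d$. By hard Lefschetz, multiplication by $L$ is injective on $IH^{2d-2k}(Y_s)$. So $\xi\in C^*$, and $H^k\cdot\xi\in C^{2d}=0$. This is a contradiction. ∎

### Cases (1) and (4)

By Corollary 5.2, we may assume $\dim P_i\le2$ and $\dim P_i^+\le2$ for all $i$. Lemma 2.1(2) shows that $\Sigma_i$ is finite. Applying it near each $z\in\Sigma_i$ shows that $\phi_i^{-1}(z)$ has dimension two.

We shall find a dense open set $T^\circ\subset T$ over which no flip occurs. Case (2) then finishes the proof.

For a given $T^\circ$, suppose some flip occurs over it, and let the $i$-th be the first. Then $X_i=X_0$ over $T^\circ$. Choose $z\in\Sigma_i$ over $T^\circ$. Write $P$ and $P^+$ for its fibres in $X_i$ and $X_{i+1}$. Let $L$ be the pullback to $X_i$ of a line bundle on $Z_i$ that is ample over $T$. It is trivial on $P$. It is ample on a general fibre over $T$, since $\Sigma_i$ is finite and $\dim T\ge1$.

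**Case (1).** Choose $T^\circ$ smooth and such that a resolution of $X_0$ is smooth over it. Lemma 6.1 gives $4\le5-\dim T$. This contradicts $\dim T\ge2$. ∎

**Case (4).** For a closed point $x$ of an lc pair, let $m(x)$ be the minimal log discrepancy at $x$. By [Am, §2], $m$ takes finitely many values. Also, for each proper subvariety $V$ and general $x\in V$,
$$m(x)=\dim V+\min\{a(v):v\text{ has centre }V\}. \tag{6.1}$$
Our hypothesis says that the sets $\{m\le c\}$ are closed.

On $X_0$, these sets have finitely many irreducible components in total. Choose $T^\circ$ smooth and disjoint from the images of the components that do not dominate $T$. Shrink it so that each remaining component has a resolution that is smooth over $T^\circ$.

Let $a$ be the least value of $a_i$ on divisors centred in $P$. Let $V$ be the centre of a divisor attaining it, and put $k=\dim V$. By (6.1), $V$ lies in an irreducible component $Y$ of $\{m\le a+k\}$. This component dominates $T$. Lemma 6.1 gives
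$$2\dim(Y\cap P)\le\dim Y-1 .$$
Lemma 2.1(3), applied near $z$, now gives
$$\dim(Y^+\cap P^+)\ge\dim(Y\cap P)\ge k .$$

On $X_{i+1}$ we have $m\le a+k$ at general points of $Y^+$. By semicontinuity this holds on all of $Y^+$. Apply (6.1) to a component of $Y^+\cap P^+$ of dimension at least $k$. We obtain a divisor $v$ centred in $P^+$ with $a_{i+1}(v)\le a$. Its centre on $X_i$ lies in $P$, and $a_i(v)<a$ by Lemma 2.1(1). This contradicts the choice of $a$. ∎

## 7. Proof of Theorem D

Suppose the sequence is infinite. Every exceptional divisor satisfies $a_i(v)\ge2$ for all $i$. In particular the $X_i$ are terminal. By Theorem A(2), we may assume that all $P_i$ and $P_i^+$ have codimension at least three. Put
$$\mathcal S_i=\{v:\ a_i(v)<3\text{ and the centre of }v\text{ on }X_i\text{ has codimension}\ge3\}.$$
Then $\mathcal S_{i+1}\subset\mathcal S_i$.

*The set $\mathcal S_i$ is finite.* Its members are centred in $\operatorname{Sing}X_i$. Take a resolution $W\to X_i$ on which the preimage of $\operatorname{Sing}X_i$ is a divisor. Each component of that divisor has coefficient at least one in $K_{W/X_i}$. If a member $v$ were exceptional over $W$, we would have
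$$a_i(v)=a_W(v)+v(K_{W/X_i})\ge2+1.$$
So every member is one of the exceptional divisors on $W$.

*Flipped loci.* Let $V\subset P_i^+$ have codimension three in $X_{i+1}$. Every singular terminal threefold point is the centre of a divisor of log discrepancy at most two [Ka, Ma]. If $V\subset\operatorname{Sing}X_{i+1}$, cutting by general hyperplanes therefore gives a divisor $v$ with centre $V$ and $a_{i+1}(v)\le2$. Then $a_i(v)<2$, which is impossible.

So $X_{i+1}$ is generically smooth along $V$. The blow-up $v$ of $V$ has $a_i(v)<a_{i+1}(v)=3$, and its centre on $X_i$ lies in $P_i$. Thus $v\in\mathcal S_i\setminus\mathcal S_{i+1}$. This can happen only finitely often, so we may assume that every $P_i^+$ has codimension at least four.

*Flipping loci.* We use the cycle argument of [KMM, F1]. Let $r(\cdot)$ be the dimension of the span of algebraic cycle classes in $H^{BM}_{2n-6}(\cdot,\mathbb Q)$. Put $U=X_i\setminus P_i=X_{i+1}\setminus P_i^+$. The localization sequence gives
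$$r(X_{i+1})=r(U)\le r(X_i).$$
If $P_i$ has a component of codimension three, its class is nonzero because $X_i$ is projective, and it restricts to zero on $U$. The inequality is then strict. So eventually $P_i$ also has codimension at least four.

Lemma 2.1(2) now gives $2(n-4)\ge n-1$, that is, $n\ge7$. ∎

## 8. Proof of Theorem E

**A nef class.** Let $S$ be the blow-up of $\mathbb P^2$ at ten very general points. The Cremona action of the Weyl group on $\operatorname{Pic}S$ preserves the intersection form, $K_S$ and the nef cone [Na]. A Coxeter element has irrational spectral radius greater than one, namely Lehmer's number [Mc].

By the Perron–Frobenius theorem for cones, it has a nef eigenvector $\vartheta\ne0$ for this eigenvalue. Then $\vartheta^2=K_S\cdot\vartheta=0$, and no nonzero multiple of $\vartheta$ is rational. By the Hodge index theorem, every nef class orthogonal to $\vartheta$ is a multiple of $\vartheta$. This has two consequences.

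(a) $\vartheta\cdot C>0$ for every irreducible curve $C$ with $C^2\ge0$.

(b) $\vartheta+tK_S$ is not pseudo-effective for any $t>0$.

To prove (b), suppose the class is pseudo-effective. It is orthogonal to $\vartheta$. So its Zariski decomposition has the form $c\vartheta+N$, where the components of $N$ are orthogonal to $\vartheta$. The projection of $K_S$ to the orthogonal complement of these components is rational and equals $(c-1)\vartheta/t$. Hence $c=1$ and $tK_S\equiv N\ge0$. This is impossible on a rational surface.

**The threefold.** Let $p:W\to S$ be the $\mathbb P^1$-bundle compactifying the total space of $K_S$. Let $E$ be the zero section and $E_\infty$ the section at infinity. Then
$$E|_E\sim K_S,\qquad E_\infty\sim E-p^*K_S,\qquad K_W\sim-2E_\infty .$$
The lines through one of the ten points give a conic bundle $S\to\mathbb P^1$, on which $-K_S$ is relatively ample. So $E_\infty$ is semiample over $\mathbb P^1$. It defines a crepant birational morphism $W\to X'$ that contracts $E$ to a curve and is an isomorphism on $U=W\setminus E$.

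Let $X_0\to X'$ be a small $\mathbb Q$-factorialization. Let $\mathbf M$ be the nef b-divisor given by a representative of $p^*\vartheta$. Rescale $\vartheta$ so that $(X_0,0,\mathbf M)$ is klt.

Suppose $X_i$ is projective and $\mathbb Q$-factorial, contains $U$ with complement of codimension at least two, and $(X_i,0,\mathbf M)$ is klt. We construct a flip to a model with the same properties.

Put $M=\mathbf M_{X_i}$. Take a common resolution $r:\widehat W\to X_i$, $q:\widehat W\to W$ that is an isomorphism over $U$. By the negativity lemma,
$$r^*M=q^*p^*\vartheta+F,$$
with $F\ge0$ supported outside $U$. In particular, $M\cdot C\ge0$ for every curve $C$ meeting $U$.

**The divisor $M$ is not nef.** The strict transform $\widehat E$ of $E$ is covered by $r$-contracted curves. By (a), $F$ is negative on a general such curve. So the coefficient $t$ of $\widehat E$ in $F$ is positive, and $q_*r^*M=p^*\vartheta+tE$.

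If $M$ were nef, the negativity lemma would write $q^*(p^*\vartheta+tE)$ as $r^*M$ plus an effective $q$-exceptional divisor. Restricting to $\widehat E$ and pushing forward to $E$ would make $\vartheta+tK_S$ pseudo-effective. This contradicts (b).

**The flip.** Choose an ample $\mathbb Q$-divisor $H$ such that $M+H$ is not nef. Choose an effective $\Delta\sim_{\mathbb R}M+H$ with $(X_i,\Delta)$ klt [BZ, §4]. Then
$$K_{X_i}+\Delta+2E_\infty\sim_{\mathbb R}M+H .$$
The non-lc locus of $(X_i,\Delta+2E_\infty)$ is $E_\infty\subset U$, and $M+H$ is ample on it. The cone and contraction theorem for arbitrary pairs [F3, Theorem 1.1] therefore gives the contraction of an $(M+H)$-negative extremal ray.

Every contracted curve is $M$-negative, so it misses $U$. Thus the contraction is small, is an isomorphism on $U$, and is numerically trivial for $K_{X_i}\sim-2E_\infty$. It is negative for both $K_{X_i}+\Delta$ and $K_{X_i}+M$.

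Its $(K_{X_i}+\Delta)$-flip $X_{i+1}$ exists and is $\mathbb Q$-factorial [BCHM]. Since the contraction is extremal, this is also the $(K_{X_i}+M)$-flip. The new pair is klt by Lemma 2.1(1), and $X_{i+1}$ contains $U$ with complement of codimension at least two. The construction therefore continues forever. ∎

## References

- [AHK] V. Alexeev, C. Hacon, Y. Kawamata, *Termination of (many) 4-dimensional log flips*, Invent. Math. 168 (2007).
- [Al] V. Alexeev, *Two two-dimensional terminations*, Duke Math. J. 69 (1993).
- [Am] F. Ambro, *On minimal log discrepancies*, Math. Res. Lett. 6 (1999).
- [BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).
- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [Bi] C. Birkar, *Ascending chain condition for log canonical thresholds and termination of log flips*, Duke Math. J. 136 (2007).
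- [BZ] C. Birkar, D.-Q. Zhang, *Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs*, Publ. Math. IHÉS 123 (2016).
- [CT] G. Chen, N. Tsakanikas, *On the termination of flips for log canonical generalized pairs*, Acta Math. Sin. (Engl. Ser.) 39 (2023).
- [El] R. Elkik, *Solutions d'équations à coefficients dans un anneau hensélien*, Ann. Sci. ÉNS 6 (1973).
- [F1] O. Fujino, *Termination of 4-fold canonical flips*, Publ. RIMS 40 (2004).
- [F2] O. Fujino, *Addendum to "Termination of 4-fold canonical flips"*, Publ. RIMS 41 (2005).
- [F3] O. Fujino, *Fundamental theorems for the log minimal model program*, Publ. RIMS 47 (2011).
- [Fl] H. Flenner, *Divisorenklassengruppen quasihomogener Singularitäten*, J. reine angew. Math. 328 (1981).
- [Ha] K. Hashizume, *Full termination of MMP for klt pairs with big boundaries*, arXiv:2609.33679.
- [HL] J. Han, Z. Li, *Weak Zariski decompositions and log terminal models for generalized pairs*, Math. Z. 302 (2022).
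- [HLZ] J. Han, J. Liu, Z. Zhuang, *Effective termination of general type MMPs in dimension at most five*, arXiv:2509.01501.
- [HMX] C. Hacon, J. McKernan, C. Xu, *ACC for log canonical thresholds*, Ann. of Math. 180 (2014).
- [Ka] Y. Kawamata, *The minimal discrepancy coefficients of terminal singularities in dimension three*, appendix to V. V. Shokurov, *3-fold log flips*, Russian Acad. Sci. Izv. Math. 40 (1993).
- [KM] J. Kollár, S. Mori, *Birational geometry of algebraic varieties*, Cambridge Univ. Press, 1998.
- [KMM] Y. Kawamata, K. Matsuda, K. Matsuki, *Introduction to the minimal model problem*, Adv. Stud. Pure Math. 10 (1987).
- [La] A. Landi, *Minimal log discrepancies are lower semicontinuous and bounded*, arXiv:2611.30971.
- [Li] J. Lipman, *Rational singularities, with applications to algebraic surfaces and unique factorization*, Publ. Math. IHÉS 36 (1969).
- [LMT] V. Lazić, J. Moraga, N. Tsakanikas, *Special termination for log canonical pairs*, Asian J. Math. 27 (2023).
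- [Ma] D. Markushevich, *Minimal discrepancy for a terminal cDV singularity is 1*, J. Math. Sci. Univ. Tokyo 3 (1996).
- [Mc] C. McMullen, *Dynamics on blowups of the projective plane*, Publ. Math. IHÉS 105 (2007).
- [Mo] J. Moraga, *Termination of pseudo-effective 4-fold flips*, arXiv:1802.10202.
- [Na] M. Nagata, *On rational surfaces II*, Mem. Coll. Sci. Univ. Kyoto 33 (1960).
- [O1] OpenAI, *Termination for projective log canonical fourfolds with rational boundary*, preprint, September 2026, github.com/openai/math.
- [O2] OpenAI, *Termination of generalized log canonical flips on compact Kähler fourfolds*, preprint, October 2026, github.com/openai/math.
- [Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).
- [Wi] J. Wiśniewski, *On deformation of nef values*, Duke Math. J. 64 (1991).
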